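\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\newtheorem*{cdtheorem}{Theorem of Chelnokov and Dol'nikov}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{examples}{Examples}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Net}{Net}
\DeclareMathOperator{\WNet}{WNet}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\miss}{miss}

\begin{document}

\title{On transversals of families of lines and hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an $\eps$-net for lines in the plane may need order $\frac1\eps\ln\frac1\eps$ points. This matches the upper bound of Haussler and Welzl and settles a problem of Alon. For hyperplanes in $\R^m$ the exact order is $\frac m\eps\ln\frac1\eps$, and for weak nets we lose only a factor $\ln\ln\frac1\eps$. We also show that, for large $p$, Dol'nikov's conjecture on hyperplanes with the $(p,q)$-property is true for $q\ge21m\ln p$ and false for $q\le cm\ln p/\ln\ln p$.
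\end{abstract}

\maketitle

\section{The problems and the results}

The subject of this paper is the number of points needed to pierce a family of hyperplanes, or a family of sets that intersect as hyperplanes do. The letters $c$ and $C$ denote positive absolute constants.

\begin{definition}
A \emph{transversal} of a family of sets $F$ is a set meeting every member of $F$. The least size of a transversal is denoted by $\tau(F)$, and $\tau(\emptyset)=0$.
\end{definition}

The following class of families was introduced by G.R.~Chelnokov and V.L.~Dol'nikov \cite{CD}.

\begin{definition}
Put $F^0=F$, and let $F^{k+1}$ consist of the intersections of two different members of $F^k$. The family $F$ is \emph{quasialgebraic} of dimension $m$ and degree $d$, written $F\in QA^d_m$, if all members of $F^m$ have at most $d$ points. The families in $QA^1_1$ are called \emph{linear}.
\end{definition}

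\begin{examples}
The lines of an affine or projective plane form a linear family. A family of hyperplanes in $\R^m$ belongs to $QA^0_m$, and so does the family of their traces on any set. Indeed, by induction the affine hull of a member of $F^k$ has dimension at most $m-1-k$.
\end{examples}

\begin{cdtheorem}[{\cite[Theorem 1]{CD}}]
If a finite family $F\in QA^d_m$ has $\tau(F)>t\ge1$, then it has a subfamily $G$ with $\tau(G)>t$ and $|G|\le\sum_{i=0}^{d+m}t^i$.
\end{cdtheorem}

We study two classical conditions that force a small transversal. The first is that every set contains a fixed share of a given finite set.

\begin{definition}
Let $X\subset\R^m$ be finite and nonempty. A hyperplane is \emph{$\eps$-heavy} if it contains at least $\eps|X|$ points of $X$. A transversal of the family of all $\eps$-heavy hyperplanes is a \emph{weak $\eps$-net} of $X$. It is an \emph{$\eps$-net} if it is contained in $X$. By $\Net(\eps;m)$ and $\WNet(\eps;m)$ we denote the maximum over all $X$ of the least size of an $\eps$-net and of a weak $\eps$-net respectively.
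\end{definition}

The theorem of D.~Haussler and E.~Welzl \cite{HW}, in the form given in \cite{BEHW}, implies that
\begin{equation}\label{eq:HW}
\WNet(\eps;m)\le\Net(\eps;m)\le C\,\frac m\eps\ln\frac1\eps\qquad(0<\eps\le1/2).
\end{equation}
The bound of that theorem is sharp for abstract families \cite{KPW}, and for halfspaces in dimension at least four \cite{PT,KMP}.

For lines in the plane, N.~Alon \cite{Alon} proved that $\eps\Net(\eps;2)$ is unbounded, and suggested that the logarithm in \eqref{eq:HW} is needed here too. J.~Balogh and J.~Solymosi \cite{BSo} obtained a factor $(\ln\frac1\eps)^{1/3-o(1)}$. The best lower bounds known to us are
\[
\Net(\eps;2)\ge\frac c\eps\sqrt{\frac{\ln(1/\eps)}{\ln\ln(1/\eps)}}
\qquad\text{and}\qquad
\WNet(\eps;2)\ge\frac c\eps\ln\ln\frac1\eps
\]
for arbitrarily small $\eps$. The first is due to J.~Balogh and W.~Samotij \cite{BSa}, and the second is in \cite{BSo}. The polynomial lower bounds of \cite{BBZ} concern weak nets for all convex sets and do not apply to hyperplanes.

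The second condition is due to H.~Hadwiger and H.~Debrunner \cite{HD}.

\begin{definition}
Let $p\ge q\ge2$. A family has the \emph{$(p,q)$-property} if it has at least $p$ members and any $p$ of them include $q$ with a common point. By $P(p,q;m)$ we denote the supremum of $\tau(F)$ over the finite families $F$ of hyperplanes in $\R^m$ with this property.
\end{definition}

For $q\ge m+1$ this number is finite by the theorem of N.~Alon and D.~Kleitman \cite{AK}. Dol'nikov conjectured (see \cite{CD}) that
\begin{equation}\label{eq:D}
P(p,q;m)=p-q+1\qquad\text{for } m+1\le q\le p .
\end{equation}
For $q>\frac{m-1}{m}p+1$ this follows from \cite{HD}. The bound $\tau(F)\le p-q+1$ is studied in \cite{CD} for large linear families. C.~Keller and S.~Smorodinsky \cite{KS} disproved \eqref{eq:D}: they showed that $P(p,q;2)\ge p^{1+c/q}$ for $3\le q\le c(\ln p/\ln\ln p)^{1/3}$. Later lower bounds for lines and convex sets are in \cite{RN,CGS,K1}. For exact values in the cases of rectangles and convex sets see \cite{KS2,K2}. It remains to find the range in which \eqref{eq:D} is true.

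We prove the following theorems.

\begin{theorem}
There is $\eps_0>0$ such that for all $m\ge2$ and $0<\eps\le\eps_0$
\[
c\,\frac m\eps\ln\frac1\eps\le\Net(\eps;m)\le C\,\frac m\eps\ln\frac1\eps .
\]
\end{theorem}

The planar case follows from a statement about all sufficiently regular linear families.

\begin{theorem}
Let $n$ be sufficiently large and $\Delta\ge n^3$. Let $F\ne\emptyset$ be a linear family of $n$-element subsets of a finite set $V$. Suppose that every point lies in at most $\Delta$ members of $F$ and that $2n|F|\ge\Delta|V|$. Put $\lambda=10^{-4}\ln n$, and let $X$ contain each point of $V$ independently with probability $\lambda/n$. Then, with probability at least $1-e^{-\lambda/16}$,
\[
\tau\bigl(\{A\cap X:\ A\in F,\ |A\cap X|\ge\lambda/2\}\bigr)>\frac{\E|X|}{500}.
\]
\end{theorem}

\begin{corollary}
Every finite projective plane of sufficiently large order $Q$ contains a set whose $\frac1{4Q}$-nets for lines have at least $cQ\ln Q$ points.
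\end{corollary}

Indeed, take $n=\lfloor Q^{1/3}\rfloor$ lines through a point $o$, and let $V$ be their union without $o$. Apply Theorem 2, with $\Delta=Q$, to the traces on $V$ of the $Q^2$ lines avoiding $o$. With probability at least $1/2$ we also have $|X|\le2\lambda Q$.

\begin{theorem}
There is $\eps_0>0$ such that for all $m\ge2$ and $0<\eps\le\eps_0$
\[
\WNet(\eps;m)\ge c\,\frac m\eps\cdot\frac{\ln(1/\eps)}{\ln\ln(1/\eps)} .
\]
\end{theorem}

\begin{theorem}
Let $F\in QA^d_m$ be a finite family of nonempty sets with the $(p,q)$-property, and put $r=d+m$. If
\[
q>20r\ln p+20r(r+2)\ln(20r\ln p),
\]
then $\tau(F)\le p-q+1$.
\end{theorem}

\begin{theorem}
Let $m\ge2$ and let $p$ be sufficiently large in terms of $m$.
\begin{enumerate}
\item[(a)] If $21m\ln p\le q\le p$, then $P(p,q;m)=p-q+1$.
\item[(b)] If $m+1\le q\le cm\ln p/\ln\ln p$, then $P(p,q;m)>p$.
\item[(c)] If $2\le q\le cm\ln p$, then some family $F\in QA^0_m$ of traces of hyperplanes on a finite subset of $\R^m$ has the $(p,q)$-property and $\tau(F)>p$.
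\end{enumerate}
\end{theorem}

\begin{remark}
Thus for the class $QA^0_m$ the bound $p-q+1$ starts to hold when $q$ has order exactly $m\ln p$, and for linear families when $q$ has order exactly $\ln p$. We do not know whether the double logarithms in Theorem 3 and Theorem 5(b) can be removed.
\end{remark}

\begin{remark}
Random subsets of grids were already used in \cite{BSo,BSa}, where they are analysed by hypergraph containers. We use instead the principle that revealing a random part of a random object makes the rest nearly independent. It comes from the pinning lemma of A.~Montanari \cite{Mo} and of P.~Raghavendra and N.~Tan \cite{RT}. G.~Kozma and W.~Samotij \cite{KoS} applied it to lower tails in random hypergraphs. For Theorem 2 we need a version in which the loss on a set $A$ is exponential only in the number of transversal points in $A$, and not in $|A|$. It is given by Lemmas 1 and 2.
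\end{remark}

\section{Basic definitions and notation}

We write $S+u$ for $S\cup\{u\}$ and $S-u$ for $S\setminus\{u\}$. A \emph{$\rho$-random subset} of a set contains each of its points independently with probability $\rho$.

\begin{definition}
For a finite family $G$ put $G_x=\{A\in G:x\in A\}$ and
\[
\dep(G)=\max_x|G_x|,\qquad\miss(G)=|G|-\dep(G)=\min_x|G\setminus G_x| .
\]
\end{definition}

If the members of $G$ are nonempty, then $\tau(G)\le1+\miss(G)$. If $G\cap G'=\emptyset$, then $\miss(G\cup G')\ge\miss(G)+\miss(G')$. Note also that the class $QA^d_m$ is closed under taking subfamilies.

\begin{proposition}
Let $G\in QA^d_m$ be a nonempty finite family of nonempty sets, and put $r=d+m$. Then $G$ has a nonempty subfamily of at most $r+1$ sets with the same intersection as $G$. If this intersection is nonempty, then $r$ sets suffice.
\end{proposition}

We call such a subfamily a \emph{base} of $G$.

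\begin{proof}
Suppose that the intersection contains a point $x$. Let $A_1,\dots,A_j$ be a minimal nonempty subfamily with the same intersection. We may assume $j\ge2$ and $j>m$. There are points $x_i\notin A_i$ lying in all $A_l$ with $l\ne i$. So different subfamilies of $A_1,\dots,A_j$ have different intersections, and by induction the intersection of any $i+1$ of these sets lies in $G^i$. The set $A_1\cap\dots\cap A_{m+1}\in G^m$ contains the points $x,x_{m+2},\dots,x_j$. Hence $j-m\le d$.

If the intersection is empty, take a minimal subfamily with empty intersection, set one member aside, and apply the first case to the others.
\end{proof}

We use a grid of the kind introduced by G.~Elekes \cite{El}.

\begin{definition}
For integers $n,\Delta\ge2$ let $\Lambda$ be the family of lines $y=ux+b$ with integers $0\le u<\Delta$ and $0\le b<2n\Delta$. Put
\[
V=\mathbb Z^2\cap\bigl([0,n)\times[0,3n\Delta)\bigr),\qquad
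U=\mathbb Z^2\cap\bigl([0,n)\times[n\Delta,2n\Delta)\bigr).
\]
The \emph{multiplicity} of a point of the real projective plane is the number of lines of $\Lambda$ through it.
\end{definition}

Thus $|\Lambda|=2n\Delta^2$, $|V|=3n^2\Delta$ and $|U|=n^2\Delta$. Every line of $\Lambda$ has exactly $n$ points in $V$. The multiplicity is exactly $\Delta$ at the points of $U$, at most $\Delta$ at every affine point, and at most $2n\Delta$ at infinity.

\begin{proposition}
Let $K$ be a positive integer and $\Delta\ge2K$. Then every line of $\Lambda$ contains at most $16nK^2+1$ points of multiplicity at least $\Delta/K$.
\end{proposition}

\begin{proof}
Let an affine point $(x,y)$ lie on $j\ge\Delta/K$ lines. Their slopes are $u_1<\dots<u_j$ and their constant terms are $b_i=y-u_ix$. Put $g=\min_i(u_{i+1}-u_i)$. Then $gx$ is an integer, and
\[
(j-1)g\le u_j-u_1<\Delta,\qquad(j-1)|gx|\le|b_j-b_1|<2n\Delta .
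\]
Since $j-1\ge\Delta/(2K)$, we get $g<2K$ and $|gx|<4nK$. This leaves at most $16nK^2$ values of $x$. A line has one more point at infinity.
\end{proof}

The next statement reduces Theorems 1 and 3 to the plane. The same device is used for halfspaces in \cite{KMP}.

\begin{proposition}
Let $X_0\subset\R^2$ be finite and nonempty, $t>0$ and $m\ge2$. If no set of at most $t$ points of $X_0$ meets all its $2\eps$-heavy lines, then $\Net(\eps;m)>mt/8$. If no set of at most $t$ points of the projective plane meets all these lines, then $\WNet(\eps;m)>mt/8$.
\end{proposition}

\begin{proof}
Put $h=\lfloor(m+1)/3\rfloor\ge m/4$. Take $h$ disjoint triples of vertices of a simplex in $\R^m$. They span disjoint planes $\Pi_1,\dots,\Pi_h$. Place a copy of $X_0$ in each plane, and let $X$ be the union of the copies. The barycentric coordinates of a point $z\in\R^m$ split into blocks $z_1,\dots,z_h\in\R^3$ and possibly one shorter block $z_{h+1}$.

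Let $|Z|\le ht/2$, where $Z\subset X$ in the first case and $Z\subset\R^m$ in the second. Assign each $z\in Z$ to the first index $i$ with $z_i\ne0$. For $i\le h$ the vector $z_i$ represents a point of the projective closure of $\Pi_i$, and this point is $z$ itself if $z\in X$.

At least $h/2$ indices $i\le h$ receive at most $t$ points. For each such index choose a linear form $\varphi_i$ that defines a $2\eps$-heavy line in $\Pi_i$ and does not vanish on the assigned vectors $z_i$. For every other index choose any linear form $\varphi_i$ that does not vanish on the assigned vectors. For generic nonzero $c_i$ the affine function $\sum_ic_i\varphi_i(z_i)$ has no zero in $Z$. It is not identically zero, and it vanishes on at least $\frac h2\cdot2\eps|X_0|=\eps|X|$ points of $X$. So $Z$ misses an $\eps$-heavy hyperplane.
\end{proof}

\section{Proof of Theorems 1 and 2}

The plan is to treat a supposed small transversal $Z\subset X$ as a random set, to reveal a random part of it, and to predict the other points. Lemmas 1 and 2 show that these predictions determine the probability that $Z$ misses a typical member of $F$. Lemma 3 shows that very few points can be predicted with confidence. It will follow that $Z$ misses too many members.

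\begin{definition}
Let $Z$ be a random subset of a finite set $V$, with an arbitrary distribution. Let $0<\theta<1$, and let $T$ be a $\theta$-random subset of $Z$. For $v\in V$ and $S\subset V$ the \emph{prediction} is
\[
f_v(S)=\Pr(v\in Z\mid T-v=S-v).
\]
We put $f_v(S)=0$ if the condition has probability zero. The \emph{influence} of $u$ on $v$ is
\[
J(u,v)=\E\Bigl[\mathbf 1_{u\in T}\bigl(f_v(T)-f_v(T-u)\bigr)^2\Bigr].
\]
\end{definition}

The function $f_v$ is not random. The value $f_v(S)$ does not depend on whether $v\in S$, so $J(v,v)=0$.

\begin{lemma}
There is $\theta\in[\frac12,\frac34]$ such that $\sum_{u,v\in V}J(u,v)\le|V|$.
\end{lemma}

\begin{proof}
Fix $v$ and write $f=f_v$. For $S\subset V-v$ put
\[
b(S)=\Pr(T-v=S)=\E\Bigl[\mathbf 1_{S\subset Z}\,\theta^{|S|}(1-\theta)^{|Z-v|-|S|}\Bigr].
\]
The number $a(S)=f(S)b(S)$ is given by the same expectation with an extra factor $\mathbf 1_{v\in Z}$. Differentiating in $\theta$, we get
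\[
\theta\,b'(S)=|S|\,b(S)-\sum_{u\notin S+v}b(S+u),
\]
and the same identity for $a$.

The collection of sets $S$ with $b(S)>0$ does not depend on $\theta$ and is closed under taking subsets. Below, $S$ runs over this collection and $u\notin S+v$. For
\[
\Psi(\theta)=\E f(T)^2=\sum_S\frac{a(S)^2}{b(S)}
\]
we have $\Psi'=\sum_S\bigl(2f(S)a'(S)-f(S)^2b'(S)\bigr)$. Therefore
\begin{align*}
\theta\,\Psi'
&=\sum_S|S|f(S)^2b(S)-\sum_{S,u}\bigl(2f(S)f(S+u)-f(S)^2\bigr)b(S+u)\\
&=\sum_{S,u}\bigl(f(S+u)-f(S)\bigr)^2b(S+u)=\sum_uJ(u,v).
\end{align*}
In the second step we used $\sum_S|S|f(S)^2b(S)=\sum_{S,u}f(S+u)^2b(S+u)$.

Put $\pi=\Pr(v\in Z)$. Then $\pi^2\le\Psi(\theta)\le\pi$, so $\Psi$ varies by at most $1/4$. Summing over $v$ gives
\[
\int_{1/2}^{3/4}\sum_{u,v}J(u,v)\,\frac{d\theta}\theta\le\frac{|V|}4 .
\]
It remains to note that $\ln\frac32>\frac14$.
\end{proof}

\begin{lemma}
Let $\theta\in[\frac12,\frac34]$, $A\subset V$ and $|A|=n$. Put $J(A)=\sum_{u,v\in A}J(u,v)$. Then for every positive integer $s$
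\[
\Bigl|\Pr(Z\cap A=\emptyset)-\E\prod_{v\in A}\bigl(1-f_v(T)\bigr)\Bigr|
\le2\sqrt{ns4^sJ(A)}+2n\Pr(|Z\cap A|>s).
\]
\end{lemma}

\begin{proof}
Put $R=T\setminus A$ and $D=\sum_{v\in A}\E|f_v(T)-f_v(R)|$. We first show that the left side is at most $2D$.

Consider the variables $\xi_v=1-\mathbf 1_{v\in T}/\theta$. (An estimator of this type goes back to \cite{GT}.) Since $\theta\ge1/2$, we have $|\xi_v|\le1$. Given $Z$ they are independent, with mean $0$ for $v\in Z$ and with value $1$ for $v\notin Z$. Hence
\[
\E\prod_{v\in A}\xi_v=\Pr(Z\cap A=\emptyset),\qquad\E[\xi_v\mid T-v]=1-f_v(T).
\]
Replace the factors $\xi_v$ by $1-f_v(R)$ one at a time. When the factor of $v$ is replaced, the product of the others is a function of $T-v$ of absolute value at most $1$. So the expectation changes by at most $\E|f_v(T)-f_v(R)|$, and the total change is at most $D$. Replacing all $f_v(R)$ by $f_v(T)$ changes it by at most $D$ again.

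Now we bound $D$. Suppose that $|Z\cap A|\le s$. Pass from $R$ to $T$ by adding the points of $T\cap A$ one at a time. The Cauchy--Schwarz inequality gives
\[
\bigl(f_v(T)-f_v(R)\bigr)^2\le s\sum_{S\subset Z\cap A}\ \sum_{u\in S}\bigl(f_v(R\cup S)-f_v((R\cup S)-u)\bigr)^2 .
\]
Given $Z$ and $R$, each $S\subset Z\cap A$ is equal to $T\cap A$ with probability at least $4^{-s}$. Consequently
\[
\sum_{v\in A}\E\Bigl[\mathbf 1_{|Z\cap A|\le s}\bigl(f_v(T)-f_v(R)\bigr)^2\Bigr]\le s4^sJ(A).
\]
By the Cauchy--Schwarz inequality again, $D\le\sqrt{ns4^sJ(A)}+n\Pr(|Z\cap A|>s)$.
\end{proof}

\begin{lemma}
Let $X$ be a $\rho$-random subset of $V$, conditioned on an event of probability at least $\eta>0$. Let $T$ be any random set with $T\subset X$. Let $\Phi$ be a fixed map that assigns to each $S\subset V$ a subset of $V\setminus S$. Then
\[
\ln\frac1\rho\cdot\E|X\cap\Phi(T)|\le\E|\Phi(T)|+\rho|V|+\ln\frac1\eta .
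\]
\end{lemma}

\begin{proof}
Put $M(S)=\rho^{-|X\cap\Phi(S)|}e^{-|\Phi(S)|}$. Before conditioning, the expectation of $\mathbf 1_{S\subset X}M(S)$ for a fixed $S$ equals
\[
\rho^{|S|}\Bigl(\frac{2-\rho}e\Bigr)^{|\Phi(S)|}\le\rho^{|S|}.
\]
Since $M(T)\le\sum_{S\subset X}M(S)$, after conditioning we have $\E M(T)\le\eta^{-1}(1+\rho)^{|V|}$. Now use $\E\ln M(T)\le\ln\E M(T)$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Put
\[
\rho=\frac\lambda n,\qquad N=\rho|V|,\qquad\eta=e^{-\lambda/16},\qquad s=\Bigl\lfloor\frac{\ln n}2\Bigr\rfloor .
\]
Assume the theorem is false. Then with probability at least $\eta$ there is $Z\subset X$ with $|Z|\le N/500$ that meets every $A\in F$ with $|A\cap X|\ge\lambda/2$. Choose one such $Z$ for each such $X$. From now on all probabilities are conditioned on this event.

Take $\theta$ from Lemma 1, with the corresponding $T$ and $f_v$. Let $A$ be a uniformly random member of $F$, independent of everything else. For every $v\in V$
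\begin{equation}\label{eq:deg}
\Pr(v\in A)\le\frac\Delta{|F|}\le\frac{2n}{|V|}=\frac{2\lambda}N .
\end{equation}

We estimate $\Pr(Z\cap A=\emptyset)$ in two ways. Before conditioning, $|X\cap A|$ is binomial with mean $\lambda$. By the choice of $Z$ and Chernoff's bound,
\begin{equation}\label{eq:up}
\Pr(Z\cap A=\emptyset)\le\Pr(|X\cap A|<\lambda/2)\le\eta^{-1}e^{-\lambda/8}=e^{-\lambda/16}.
\end{equation}

For the lower estimate we first bound the error in Lemma 2. We have
\[
\Pr(|Z\cap A|>s)\le\eta^{-1}\Bigl(\frac{e\lambda}{s+1}\Bigr)^{s+1}\le\eta^{-1}(2e\cdot10^{-4})^{(\ln n)/2}\le n^{-2}.
\]
Since $F$ is linear, two different points lie in at most one member. So Lemma 1 gives $\E J(A)\le|V|/|F|\le2n/\Delta\le2n^{-2}$. Also $4^s\le n^{0.7}$. Averaging Lemma 2 over $A$, for large $n$ we obtain
\begin{equation}\label{eq:low}
\Pr(Z\cap A=\emptyset)\ge\E\prod_{v\in A}\bigl(1-f_v(T)\bigr)-n^{-0.1}.
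\end{equation}

Next consider the set $B=\{v:f_v(T)>1/2\}$, and put $\Phi(T)=B\setminus T$. The event $v\in B$ is determined by $T-v$. Given $T-v$, the probability that $v\in Z\setminus T$ is $(1-\theta)f_v(T)$. Hence
\[
\E|X\cap\Phi(T)|\ge\E|Z\cap\Phi(T)|\ge\tfrac18\,\E|B| .
\]
Since $N\ge\lambda$, Lemma 3 gives $\bigl(\frac18\ln\frac1\rho-1\bigr)\E|B|\le2N$. So $\E|B|\le20N/\ln n$ for large $n$. By \eqref{eq:deg},
\[
\Pr(A\cap B\ne\emptyset)\le\frac{40\lambda}{\ln n}<\frac14,\qquad
\E\sum_{v\in A}f_v(T)\le\frac{2\lambda}N\,\E|Z|\le\frac\lambda{250}.
\]
Thus with probability at least $1/2$ we have both $A\cap B=\emptyset$ and $\sum_{v\in A}f_v(T)\le4\lambda/250$. Since $1-x\ge e^{-2x}$ on $[0,\frac12]$, the product in \eqref{eq:low} is then at least $e^{-8\lambda/250}$. Comparing \eqref{eq:up} and \eqref{eq:low}, we get
\[
\tfrac12e^{-0.032\lambda}\le e^{-0.0625\lambda}+n^{-0.1}.
\]
As $\lambda=10^{-4}\ln n$, this is false for large $n$.
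\end{proof}

\begin{proof}[Proof of Theorem 1]
The upper bound is \eqref{eq:HW}. For the lower bound put $n=\lfloor(24\eps)^{-1/4}\rfloor$ and $\Delta=n^3$. The traces of the lines of $\Lambda$ on the grid $V$ satisfy the conditions of Theorem 2, with $\E|X|=3\lambda n^4$.

By Markov's inequality, $|X|\le6\lambda n^4$ with probability at least $1/2$. So some set $X$ satisfies both this bound and the conclusion of Theorem 2. Since $2\eps|X|\le\lambda/2$, every line with at least $\lambda/2$ points of $X$ is $2\eps$-heavy. Hence no subset of $X$ with at most
\[
t=\frac{3\lambda n^4}{500}\ge\frac c\eps\ln\frac1\eps
\]
points meets all $2\eps$-heavy lines. Now apply Proposition 3.
\end{proof}

\section{Proof of Theorem 3}

Now the transversal may use arbitrary points of the plane. We take a much sparser random set, so that a typical line of $\Lambda$ misses the transversal. We use the following local form of the pinning lemma \cite{Mo,RT}. Here $H$ and $I$ denote entropy and mutual information, with natural logarithms.

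\begin{lemma}
Let $\sigma_v$, for $v$ in a finite set $\Omega$, be random variables taking at most three values each. Let $0<\theta_0<1/2$. There are $\theta\in[\theta_0,2\theta_0]$ and numbers $I(u,v)\ge0$ with
\[
\sum_{u\ne v}I(u,v)\le\frac{2|\Omega|}{\theta_0}
\]
such that the following holds. Let $R$ be a $\theta$-random subset of $\Omega$, independent of $\sigma$. For $S\subset\Omega$ let $e(S)$ be the total variation distance between the law of $\sigma_S=(\sigma_v)_{v\in S}$ given $(R,\sigma_R)$ and the product of its marginals. If $|S|\le k+1$, then
\[
\bigl(\E\,e(S)\bigr)^2\le\theta_0^{-k}\sum_{u,v\in S,\ u\ne v}I(u,v).
\]
\end{lemma}

\begin{proof}
Put $I(u,v)=\E_R\,I(\sigma_u;\sigma_v\mid\sigma_R)$, where the information is computed for a fixed $R$ and then averaged. We have
\[
-\frac d{d\theta}\,\E_RH(\sigma_v\mid\sigma_R)=\sum_u\E_R\,I(\sigma_u;\sigma_v\mid\sigma_{R-u})\ge\sum_{u\ne v}I(u,v),
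\]
because $I(\sigma_u;\sigma_v\mid\sigma_R)=0$ when $u\in R$. The entropy lies between $0$ and $\ln3<2$. Summing over $v$ and integrating over $[\theta_0,2\theta_0]$, we find the required $\theta$.

Let $S=\{v_1,v_2,\dots\}$ and $S_j=\{v_1,\dots,v_{j-1}\}$. By Pinsker's inequality and the chain rule,
\[
\E\,e(S)^2\le\E_R\Bigl[\sum_iH(\sigma_{v_i}\mid\sigma_R)-H(\sigma_S\mid\sigma_R)\Bigr]
=\sum_{j<i}\E_R\,I(\sigma_{v_i};\sigma_{v_j}\mid\sigma_{R\cup S_j}).
\]
The set $R\cup S_j$ is distributed as $R$ conditioned on $S_j\subset R$. This condition has probability at least $\theta_0^k$. So each term is at most $\theta_0^{-k}I(v_i,v_j)$.
\end{proof}

\begin{lemma}
Let $k$ be a sufficiently large integer, $n=100k$, $K=n^{5k}$ and $K^{15}\le\Delta\le K^{16}$. Put $N=\Delta/n$. There is a set $X\subset U$ with $N/2\le|X|\le2N$ and the following property. No set of at most $N/4$ points of the projective plane meets all lines of $\Lambda$ that contain at least $k$ points of $X$.
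\end{lemma}

\begin{proof}
Assume the contrary. Put $\rho=n^{-3}$, so that $N=\rho|U|$. Let $X$ be a $\rho$-random subset of $U$ conditioned on $N/2\le|X|\le2N$. By Chebyshev's inequality this condition has probability at least $1/2$. For each such $X$ choose a transversal $Z$ of the lines in question with $|Z|\le N/4$, and put $Y=X\setminus Z$. Then $|Y|\ge N/4$. We will show that $\E|Y|<N/4$.

Let $\Omega\supset U$ be the set of points of multiplicity at least $\Delta/K$. By Proposition 2 every line of $\Lambda$ has at most $K^3$ points in $\Omega$. Counting incidences gives $|\Omega|\le K^4|\Lambda|/\Delta$, and in particular $\ln|\Omega|=O(n\ln n)$. For $v\in\Omega$ put $\sigma_v=1$ if $v\in Y$, $\sigma_v=2$ if $v\in Z$, and $\sigma_v=0$ otherwise. Apply Lemma 4 with $\theta_0=n^{-2}$, and put
\[
g_v=\Pr(v\in Y\mid R,\sigma_R),\qquad h_v=\Pr(v\in Z\mid R,\sigma_R),\qquad B=\{v\in U:g_v\ge\rho/10\}.
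\]

\emph{Step 1: $\E|B|\le0.04\,|U|$.}
Let $\ell$ be a uniformly random line of $\Lambda$, independent of everything else. We introduce three quantities depending on $\ell$, $R$ and $\sigma_R$.

Let $h_\ell=\sum_{z\in\ell\cap\Omega}h_z$. Every point of the projective plane lies on $\ell$ with probability at most $1/\Delta$. So $\E h_\ell\le N/(4\Delta)=1/(4n)$.

Let $w_\ell$ be the conditional probability that $\ell$ meets $Z\setminus\Omega$. Then
\[
\E w_\ell\le\frac N4\cdot\frac\Delta{K|\Lambda|}\le\frac1K .
\]

Let $e_\ell$ be the sum, over the $k$-element sets $S\subset\ell\cap U$, of
\[
e(S)+\sum_{z\in(\ell\cap\Omega)\setminus S}e(S+z).
\]
In all there are at most $n^k(K^3+1)\le K^4$ terms. Two points lie on at most one line, so the mean of the sum of $I(u,v)$ over the pairs in $\ell\cap\Omega$ is at most $2|\Omega|/(\theta_0|\Lambda|)$. Since $2\theta_0^{-k-1}\le K$, Lemma 4 and the concavity of the square root give
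\[
\E e_\ell\le K^4\sqrt{2\theta_0^{-k-1}K^4/\Delta}\le\frac1K .
\]

Suppose that $\ell$ contains a $k$-element set $S\subset B$. Put $\pi=\prod_{v\in S}g_v$, so that $\pi\ge n^{-4k}$. Whenever $S\subset Y$, the line $\ell$ contains a point of $Z\setminus S$. Thus
\[
\Pr(S\subset Y\mid R,\sigma_R)\le w_\ell+\sum_{z\in(\ell\cap\Omega)\setminus S}\Pr(S\subset Y,\ z\in Z\mid R,\sigma_R).
\]
Replacing the joint probabilities by products, we get $\pi(1-h_\ell)\le w_\ell+e_\ell$. So either $h_\ell\ge1/2$ or $w_\ell+e_\ell\ge n^{-4k}/2$. By Markov's inequality,
\[
\Pr(|\ell\cap B|\ge k)\le\frac1{2n}+4n^{-k}\le0.01 .
\]
Hence $\E|\ell\cap B|\le k+0.01n=2k$. Each point of $U$ lies on $\ell$ with probability exactly $1/(2n\Delta)$. Therefore $\E|B|\le4kn\Delta=0.04\,|U|$.

\emph{Step 2: $\E|X\cap B|\le0.08N+o(N)$ as $k\to\infty$.}
Fix $R$. Then $B$ is a function $B(\xi)$ of the value $\xi$ of $\sigma_R$. Let $|\xi|$ be the number of nonzero entries of $\xi$. For a fixed $\xi$ the expectation of
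\[
\exp\bigl(|X\cap B(\xi)|-2\rho|B(\xi)|\bigr)
\]
is at most $1$ before the conditioning on $|X|$, and so at most $2$ after it. Summing over all $\xi$ with weights $|\Omega|^{-|\xi|}$, we get
\[
\E\exp\bigl(|X\cap B|-2\rho|B|-|\sigma_R|\ln|\Omega|\bigr)\le2\Bigl(1+\frac2{|\Omega|}\Bigr)^{|R|}\le e^3 .
\]
Now average over $R$ and apply Jensen's inequality. Since $\E|\sigma_R|\le3\theta N\le6N/n^2$, we obtain
\[
\E|X\cap B|\le2\rho\,\E|B|+\frac{6N\ln|\Omega|}{n^2}+3\le0.08N+o(N).
\]

Finally, $\E|Y\setminus B|=\E\sum_{v\in U\setminus B}g_v\le\rho|U|/10=0.1N$. Thus $\E|Y|\le0.18N+o(N)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Write $n=100k$ and $K(k)=n^{5k}$. For a small $\eps$ take the largest $k$ with $K(k)^{15}\le kn/(4\eps)$, and put $\Delta=\lfloor kn/(4\eps)\rfloor$. Then $k\ge c\ln\frac1\eps/\ln\ln\frac1\eps$. By the maximality of $k$ we have $\Delta\le K(k+1)^{15}\le K(k)^{16}$.

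Take $X$ from Lemma 5. Since $2\eps|X|\le4\eps\Delta/n\le k$, every line with at least $k$ points of $X$ is $2\eps$-heavy. Now apply Proposition 3 with $t=N/4\ge k/(32\eps)$.
\end{proof}

\section{Proof of Theorem 4}

In this section all families are finite, consist of nonempty sets and belong to $QA^d_m$. We put $r=d+m$. The first lemma uses linear programming duality, as in \cite{AK}.

\begin{lemma}
If $u\ge2$ is an integer and $\tau(F)\ge u$, then $F$ has a subfamily $G$ with $|G|=u$ and $\dep(G)\le20r\ln u$.
\end{lemma}

\begin{proof}
By the theorem of Chelnokov and Dol'nikov we may assume that $|F|\le\sum_{i=0}^r(u-1)^i\le u^r$. Put $L=(r+1)\ln u$. Let $W$ be the maximum of $\sum_{A\in F}w(A)$ subject to
\[
0\le w(A)\le1,\qquad\sum_{A\in F_x}w(A)\le L\quad\text{for all }x .
\]
There are only finitely many different constraints. By duality there is a function $y\ge0$ on a finite set of points such that
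\[
W=L\sum_xy(x)+\sum_{A\in F}\max\bigl(0,1-y(A)\bigr),\qquad\text{where } y(A)=\sum_{x\in A}y(x).
\]

Choose each point $x$ independently with probability $1-e^{-Ly(x)}\le Ly(x)$. A set $A$ is missed with probability $e^{-Ly(A)}$. By convexity this is at most $\max(0,1-y(A))+e^{-L}$. Adding one point for each missed set, we get a transversal. Hence
\[
u\le\tau(F)\le W+|F|e^{-L}\le W+\tfrac12 .
\]
Scaling down if necessary, we obtain a feasible $w$ whose total lies between $u-\frac12$ and $u$.

Now put each $A$ into $G$ independently with probability $w(A)$. From
\[
u-\tfrac12\le\E|G|\le u-1+u^r\Pr(|G|\ge u)
\]
we get $\Pr(|G|\ge u)\ge u^{-r}/2$.

For every nonempty $B\subset F$ with $|B|\le r$ and with a common point, fix one common point $x_B$. Put $j=\lceil e^2L\rceil$. If $|G_x|\ge r+j$ for some $x$, take a base $B$ of $G_x$ with $|B|\le r$. Then $B\subset G$, and $x_B$ lies in at least $j$ members of $G\setminus B$. Therefore
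\[
\Pr\bigl(\dep(G)\ge r+j\bigr)\le\sum_{|B|\le r}\ \prod_{A\in B}w(A)\cdot\frac{L^j}{j!}\le(1+u)^re^{-j}<\frac{u^{-r}}2 .
\]
So some $G$ has $|G|\ge u$ and $\dep(G)<r+j\le20r\ln u$. Keep $u$ of its members.
\end{proof}

\begin{lemma}
Let $G\subset F$, and let $u\ge0$ be an integer. By adding to $G$ at most $(r+1)u$ members of $F$ we can obtain a family $G'$ with
\[
\miss(G')\ge\min\bigl(\miss(G)+u,\ \miss(F)\bigr).
\]
\end{lemma}

\begin{proof}
For $i=1,\dots,u$ let $B_i$ be a base of $F\setminus(G\cup B_1\cup\dots\cup B_{i-1})$. If one of these families is empty, take $G'=F$. Otherwise put $G'=G\cup B_1\cup\dots\cup B_u$, and consider any point $x$.

If every $B_i$ has a member avoiding $x$, then at least $\miss(G)+u$ members of $G'$ avoid $x$. If $x$ lies in all members of some $B_i$, then it lies in all members of $F\setminus G'$. In this case at least $\miss(F)$ members of $G'$ avoid $x$.
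\end{proof}

\begin{proof}[Proof of Theorem 4]
Put $t=p-q+1$, and assume that $\tau(F)>t$. Then $\miss(F)\ge t$. Put $D_1=20r\ln p$ and $D_2=20r\ln D_1$.

For $G\subset F$ call $u=t-\miss(G)$ the \emph{deficit} of $G$. Since
\[
t+1\le\tau(F)\le\tau(F\setminus G)+1+\miss(G),
\]
we have $\tau(F\setminus G)\ge u$. So if $u\ge2$, Lemma 6 gives $u$ members of $F\setminus G$ of depth at most $20r\ln u$. Add them to $G$. The depth of $G$ grows by at most $20r\ln u$, and the new deficit is at most $20r\ln u$.

Start with $G=\emptyset$ and perform this step twice, skipping it whenever the deficit is at most $1$. We get a family of depth at most $D_1+D_2$ and deficit at most $D_2$. By Lemma 7 it extends to a family $G'$ with
\[
\miss(G')\ge t,\qquad\dep(G')\le D_1+(r+2)D_2<q .
\]

If $|G'|\ge p$, then any $p$ members of $G'$ violate the $(p,q)$-property. Otherwise extend $G'$ to a subfamily of $F$ with exactly $p$ members. Every point is avoided by at least $t$ of them, so it lies in at most $p-t=q-1$. In both cases we have a contradiction.
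\end{proof}

\section{Proof of Theorem 5}

(a) Families of hyperplanes belong to $QA^0_m$. For large $p$ the condition $q\ge21m\ln p$ implies the condition of Theorem 4 with $r=m$. So $P(p,q;m)\le p-q+1$. For the reverse inequality take $p-q+1$ parallel hyperplanes, and $q-1$ further hyperplanes through a point of one of them.

(b) Put $\eps=q/p$. For large $p$ we have $\eps\le\eps_0$ and $\sqrt p\le1/\eps\le p$. If the constant $c$ in (b) is small enough, Theorem 3 gives a set $X\subset\R^m$ with no weak $\eps$-net of $p$ points.

The $p$-tuples of points that meet a given hyperplane form an algebraic subset of $\R^{mp}$. By Hilbert's basis theorem, some finite family $F$ of $\eps$-heavy hyperplanes already has $\tau(F)>p$. In particular $|F|>p$. Any $p$ members of $F$ have at least $p\eps|X|=q|X|$ incidences with $X$, so some point of $X$ lies in $q$ of them. Thus $F$ has the $(p,q)$-property.

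(c) Put $\eps=q/p$ again. If $c$ is small enough, Theorem 1 gives a set $X\subset\R^m$ with no $\eps$-net of at most $p$ points. Let $F$ be the family of traces on $X$ of its $\eps$-heavy hyperplanes. Then $F\in QA^0_m$ and $|F|\ge\tau(F)>p$. The same count of incidences shows that $F$ has the $(p,q)$-property. For $m=2$ this family is linear. \qed

\end{document}
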